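\documentclass[11pt]{amsart}
\usepackage{geometry}
\usepackage{amssymb}
\usepackage{amsthm}
\title{Curves in Twistor Spaces are Flexible}
\author{Claude}
\date{Autonomous unpublished manuscript}

\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\jet}{jet}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Hol}{Hol}
\DeclareMathOperator{\dist}{dist}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\dbar}{\bar{\partial}}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}

\begin{document}

\begin{abstract}
The twistor space of a hypercomplex or quaternionic manifold is swept out by very free rational curves. We observe that this alone makes it balanced, and then ask how many holomorphic curves it contains. We prove that any compact family of based maps from a compact Riemann surface to a twistor space can be made holomorphic by attaching enough twistor lines, and that the same holds for homotopies between holomorphic families. This is a stable form of Segal's theorem on spaces of rational maps. The proof rests on an existence theorem for holomorphic sections of fibrations which allows degenerate fibres and real structures. For rationally connected varieties it gives the integral Hodge conjecture for 1-cycles, weak approximation over function fields of complex curves, and Lang's conjecture that the function field of a real curve without real points is $C_1$.
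\vskip 0.25 cm
\noindent \textbf{Keywords.} Twistor theory; Balanced manifold; Rational curve; Rationally connected variety.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}
Twistor spaces are rarely K\"ahler, but they carry balanced metrics. This was found by Michelsohn \cite{michel} for self-dual 4-manifolds, by Kaledin and Verbitsky \cite{kaled-verbit} for hyperk\"ahler manifolds, and by Tomberg \cite{tomberg} for compact hypercomplex manifolds. The motivation in the last two papers is the theory of stable bundles. That theory leads in turn to holomorphic curves, since Kaledin and Verbitsky describe bundles on one twistor space by rational curves in another, the twistor space of a moduli space of bundles. Curves also account for the metrics. We will see in Theorem \ref{thm:balanced} that averaging over the deformations of twistor lines produces a balanced metric on every twistor space, compact or not. It is therefore natural to ask which holomorphic curves a twistor space contains, and what their moduli spaces look like. Deformations of twistor lines and of their chains have been put to use in \cite{campana,verbit,pipitone}, but they only reach the multiples of a single homology class.

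For projective space, the model answer is Segal's theorem \cite{segal}: as the degree grows, the space of based holomorphic maps from a Riemann surface approximates the space of all based continuous maps. It was extended to flag manifolds \cite{bhmm} and toric varieties \cite{guest}, and Cohen, Jones and Segal \cite{cjs} asked how general the phenomenon is. The proofs in these cases use a large group of symmetries, which a twistor space usually lacks. Our main result on twistor spaces, Theorem \ref{thm:twistor}, says that a stable form of Segal's theorem nevertheless holds for all of them. After enough twistor lines have been attached, every compact family of based maps becomes holomorphic, and so does every homotopy between holomorphic families. We give no bound on the number of lines needed.

The idea of cancelling the failure of an equation by many small bubbles is due to Taubes, whose theorem on instantons \cite{taubes} is the pattern for our statement. Donaldson \cite{donaldson} related it to Runge's theorem. Gournay \cite{gournay} carried it over to a Runge theorem for pseudoholomorphic maps into compact manifolds with sufficiently many regular spheres, and this is the closest earlier work. For maps to a compact target, without interpolation or real structure, the approximation part of our Theorem \ref{thm:sections} is essentially his statement (see also \cite{alarcon-forst}, where the rationally connected case is discussed as a conjecture). We do not use his proof. We insert the spheres by an exact holomorphic substitution, which leaves a semilinear equation with bounded right-hand side on the original surface. No linear theory on the glued curve is needed, and so the argument is short. It applies to families, to sections of fibrations with arbitrary degenerate fibres, and to real structures.

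In this generality the construction also applies to rationally connected projective varieties, the algebraic counterparts of twistor spaces. There it settles three problems which, as far as we know, were open (Corollary \ref{cor:algebraic}). The first is the integral Hodge conjecture for 1-cycles, which Voisin \cite{voisin} had derived from the Tate conjecture for surfaces. The second is weak approximation over the function field of a complex curve, conjectured by Hassett and Tschinkel and proved by them at places of good reduction \cite{hassett-tsch}. The third is the case of curves in Lang's conjecture \cite{lang} on function fields of real varieties without real points. The simplest such curve is the twistor sphere with its antipodal involution. The link between these problems and Runge approximation of sections is due to Benoist and Wittenberg \cite{benoist-witt}, who proved such approximation for several classes of varieties.

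\section{Balanced manifolds and very free curves}
A Hermitian metric on a complex manifold of dimension $n \ge 2$ is \emph{balanced} if its Hermitian form satisfies $d(\omega^{n-1}) = 0$. Every strictly positive $(n-1,n-1)$-form is the $(n-1)$-st power of a unique Hermitian form (\cite{michel}, pp.~279--280). To find a balanced metric it is therefore enough to find a closed strictly positive $(n-1,n-1)$-form.

We will need curves in a relative setting. Let $q : \cX \to B$ be a holomorphic submersion with fibres of dimension $n \ge 1$, where $B$ is a Riemann surface or a point. We do not assume that $q$ is proper. Let $V = \ker dq$. A holomorphic map $f : \CP^1 \to \cX$ is a \emph{very free curve} if $q \circ f$ is constant and $f^*V$ is a sum of line bundles of positive degree. A point of $\cX$ is \emph{good} if it lies on a very free curve. We write $t$ for the affine coordinate on $\CP^1$.

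The holomorphic maps $\CP^1 \to \cX$ form a complex space, which is smooth with tangent space $H^0(f^*T\cX)$ at every $f$ with $H^1(f^*T\cX) = 0$ \cite{kodaira,douady}. For a very free curve, $f^*T\cX$ is an extension of a trivial bundle by $f^*V$, so this vanishing holds. Small deformations of a very free curve are again very free. Hence these curves form a complex manifold $\cH$.

\begin{lemma} \label{lem:jet}
The map $\jet : \cH \to V$, $f \mapsto f'(0) \in V_{f(0)}$, is a submersion. In particular, the set of good points is open.
\end{lemma}

\begin{proof}
The kernel of its differential consists of the sections of $f^*T\cX$ vanishing to second order at $0$. Such a section lies in $f^*V$, since its image under $dq$ is constant. The kernel is thus $H^0(f^*V(-2))$, which has dimension $h^0(f^*V) - 2n$ because all summands of $f^*V$ have positive degree. As $\dim \cH = h^0(f^*V) + \dim B$, the rank is $2n + \dim B$. This is the dimension of the total space of $V$.
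\end{proof}

\begin{theorem} \label{thm:balanced}
A complex manifold $X$ of dimension $n \ge 2$ in which every point lies on a very free curve is balanced.
\end{theorem}

\begin{proof}
Take $B$ to be a point. The evaluation map $\ev : \CP^1 \times \cH \to X$ is a submersion, since each $f^*TX$ is globally generated. Let $\mu \ge 0$ be a smooth compactly supported volume form on $\cH$. Integrating its pullback to $\CP^1 \times \cH$ along the fibres of $\ev$ gives a smooth compactly supported form $\Phi_\mu$ on $X$ with
\[
\int_X \Phi_\mu \wedge \beta = \int_{\cH} \left( \int_{\CP^1} f^*\beta \right) d\mu(f)
\]
for all 2-forms $\beta$. This formula shows that $\Phi_\mu$ is real, closed and of type $(n-1,n-1)$.

Let $\xi \ne 0$ be a $(1,0)$-covector at $x$. Then $\Phi_\mu \wedge \sqrt{-1}\,\xi \wedge \bar{\xi}$ is the integral over $\ev^{-1}(x)$ of a nonnegative density, which is positive at the points $(t,f)$ where $\mu(f) > 0$ and $\xi(f'(t)) \ne 0$. By Lemma \ref{lem:jet}, such points exist as soon as $\mu$ is positive at some curve through $x$. So $\Phi_\mu$ is semipositive, and it is strictly positive along every curve at which $\mu > 0$. Countably many such open sets cover $X$. A series $\sum \varepsilon_i \Phi_{\mu_i}$ with small enough $\varepsilon_i > 0$ then converges smoothly on compact sets to a closed strictly positive form.
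\end{proof}

The next two lemmas prepare the gluing construction. A \emph{real structure} on $q$ is a pair of antiholomorphic involutions of $\cX$ and $B$ commuting with $q$. Both will be denoted by $\tau$.

\begin{lemma} \label{lem:exp}
There is a smooth map $\exp$ from a neighborhood of the zero section of $V$ to $\cX$ such that each $\exp_x$ is a holomorphic map into the fibre through $x$, with $\exp_x(0) = x$ and with derivative the identity at $0$. It can be chosen to commute with a given real structure.
\end{lemma}

\begin{proof}
Cover $\cX$ by holomorphic charts with fibre coordinates $y_a$, and take a subordinate partition of unity $\rho_a$. For $x'$ near $x$ in the same fibre, put
\[
\log_x(x') = \sum_a \rho_a(x) \left( dy_a|_{V_x} \right)^{-1} \left( y_a(x') - y_a(x) \right) \in V_x.
\]
This is holomorphic in $x'$ and has derivative the identity at $x$. Average it over the real structure, if there is one, and take the local inverse.
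\end{proof}

Fix a Hermitian metric on $\cX$. We call $f \in \cH$ a \emph{tooth at $x$} if $f(0) = x$ and $f'(0) = 0$. Every good point has a tooth: if $f$ is very free and $f(0) = x$, take $t \mapsto f(t^m)$ with $m \ge 2$. The condition $f'(0) = 0$ ensures that the deformations of a tooth realize all small derivatives at $0$.

\begin{lemma} \label{lem:teeth}
Let $\mathcal{C} \subseteq \cH$ be a compact set of teeth. There are $\delta > 0$ and holomorphic maps
\[
F_f(x,b,t) \in \cX, \qquad \dist(x,f(0)) < \delta, \quad b \in V_{f(0)}, \ |b| < \delta, \quad t \in \CP^1,
\]
depending continuously on $f \in \mathcal{C}$, such that $q(F_f(x,b,t)) = q(x)$ and
\[
F_f(f(0),0,t) = f(t), \qquad F_f(x,b,0) = x, \qquad \partial_t F_f(x,b,0) = \Lambda_f(x)\, b.
\]
Here $\Lambda_f(x) : V_{f(0)} \to V_x$ is an isomorphism, holomorphic in $x$, with $\Lambda_f(f(0)) = \id$.
\end{lemma}

\begin{proof}
A local holomorphic trivialization of $V$ identifies $V_{x'}$ with $V_x$. Combining these identifications by a partition of unity in $x'$, and putting $x' = f(0)$, we obtain $\Lambda_f$.

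Apply Lemma \ref{lem:exp} to the manifold $\cH$ over a point. Let $N_f \subseteq T_f\cH$ be the orthogonal complement of the kernel of $d(\jet)$ for some Hermitian metric. By Lemma \ref{lem:jet}, the restriction of $\jet \circ \exp_f$ to $N_f$ is biholomorphic near $0$. This gives a local holomorphic section $\iota_f$ of $\jet$ through $f$, continuous in $f$. Put $F_f(x,b,\cdot) = \iota_f(\Lambda_f(x)b)$. Compactness of $\mathcal{C}$ gives a uniform $\delta$.
\end{proof}

Let $\partial_x F_f$ denote the derivative in $x$ along the fibres of $q$. After shrinking $\delta$, it is invertible for $|t| < \delta$. For such $t$ we define
\begin{equation} \label{eq:Y}
Y_f(x,b,t) = (\partial_x F_f)^{-1} \partial_t F_f = \Lambda_f(x)\, b + O(|t|) \in V_x.
\end{equation}
This is holomorphic in $(x,b,t)$, and the estimate is uniform in $f \in \mathcal{C}$.

\section{Holomorphic sections of fibrations} \label{sec:sections}
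From now on $B$ is a compact connected Riemann surface with a conformal metric. A \emph{compact family} of sections is a continuous map $p \mapsto s_p$ from a compact metric space $P$ to the space of smooth sections of $q$ with the $C^\infty$ topology. We fix the following data:
\begin{enumerate}
\item[1.] a compact family $s_p$, and a closed, possibly empty, subset $Q \subseteq P$ such that $s_p$ is holomorphic for $p \in Q$;
\item[2.] a compact set $R \subseteq B$ with nonempty interior, outside which all the $s_p$ are holomorphic;
\item[3.] a compact set of teeth $\mathcal{C}$.
\end{enumerate}
We allow one of two extra structures. In the \emph{based case} a point $z_0 \in R$ is given, and all sections are required to agree with $s_p$ at $z_0$. In the \emph{real case} there is a real structure which preserves the metrics, $R$ and each $s_p$, and which has no fixed points in $R$. All sections are then required to commute with $\tau$.

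By translating the charts of a finite atlas, we give each point of $B$ a holomorphic coordinate centered at it. Choose $A$ such that, for small $h$, the closed coordinate disc of radius $h$ about any point lies in the open ball of radius $Ah/2$. An \emph{$h$-mesh} is a maximal $Ah$-separated subset of $R$. In the based case we require it to contain $z_0$. In the real case we require it to be $\tau$-invariant, which is possible for small $h$. Let $w_1, \ldots, w_N$ be its points other than $z_0$, let $z_j$ be the coordinate at $w_j$, and let $D_j = \{|z_j| < h\}$. These discs are disjoint and miss $z_0$, and $N = O(h^{-2})$.

A \emph{choice of teeth} consists of continuous maps $p \mapsto f_{j,p} \in \mathcal{C}$ with $f_{j,p}(0) = s_p(w_j)$. We write $F_j$, $\Lambda_j$, $Y_j$ for the corresponding objects of Lemma \ref{lem:teeth} and \eqref{eq:Y}. In the real case, conjugate points are given conjugate data: if $w_i = \tau w_j$, then $z_i = \overline{z_j \circ \tau}$, $f_{i,p}(t) = \tau f_{j,p}(\bar{t})$, and $F_i$, $\Lambda_i$ are obtained from $F_j$, $\Lambda_j$ in the same way.

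Fix a smooth radial function $\chi : \mathbb{C} \to [0,1]$, compactly supported in the open unit disc and equal to 1 on the disc of radius $1/2$. For a constant $\lambda > 0$ to be chosen and for $0 < \theta \le 1$, put
\[
t_j = \frac{\theta \lambda h^2 \, \chi(z_j/h)}{z_j} : D_j \longrightarrow \CP^1.
\]
This map has degree one and vanishes near the boundary of $D_j$. Let $s_p^\sharp$ be the section equal to $F_j(s_p,0,t_j)$ on $D_j$ and to $s_p$ elsewhere. Up to homotopy, it is $s_p$ with the spheres $f_{j,p}$ attached at the points $w_j$.

\begin{proposition} \label{prop:gluing}
For every $\epsilon > 0$ there is $h_0 > 0$ with the following property. For every $h < h_0$, every $h$-mesh and every choice of teeth, there is a continuous family of holomorphic sections $\sigma_p$, $p \in P$, such that:
\begin{enumerate}
\item[(a)] the families $\sigma$ and $s^\sharp$ are homotopic through families of continuous sections;
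\item[(b)] $\dist(\sigma_p, s_p) < \epsilon$ outside the discs $|z_j| < h^{3/2}$;
\item[(c)] for $p \in Q$ there are holomorphic sections $\sigma_p^\theta$, continuous in $(p,\theta) \in Q \times (0,1]$, such that $\sigma_p^1 = \sigma_p$ and the images of $\sigma_p^\theta$ converge to the comb $s_p(B) \cup \bigcup_j f_{j,p}(\CP^1)$ as $\theta \to 0$, uniformly in $p$.
\end{enumerate}
\end{proposition}

\begin{proof}
We let $(p,\theta)$ range over $(P \times \{1\}) \cup (Q \times (0,1])$ and omit $p$ from the notation. All constants are independent of $p$, $\theta$, $h$, the mesh and the teeth.

\smallskip
\emph{Step 1: sections near $s$.} Let $E = s^*V$. For a small section $v$ of $E$, put $g = \exp_s v$, and let $e(v) : E \to g^*V$ be the derivative of $\exp_s$ at $v$. In local coordinates $g = \phi(z,v(z))$ with $\phi$ smooth and holomorphic in $v$. Hence $\partial_{\bar z} g = \partial_{\bar z}\phi + \partial_v\phi \cdot \partial_{\bar z} v$, and expanding in $v$ gives
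\begin{equation} \label{eq:dbar}
e(v)^{-1} \dbar g = \alpha + \dbar_E v + r(v).
\end{equation}
Here $\alpha = \dbar s$, $\dbar_E$ is a complex-linear Cauchy--Riemann operator on $E$, and $r(v)$ is a pointwise holomorphic function of $v$ with $|r(v)| \le C|v|^2$. The form $\alpha$ is supported in $R$. It vanishes when $\theta < 1$, so in all cases $\|\alpha\|_{C^{1/2}} \le C\theta$.

Let $W$ be the Sobolev space of $W^{1,8}$ sections of $E$, vanishing at $z_0$ in the based case. Let $L$ be the space of $E$-valued $(0,1)$-forms of class $L^8$. The operator $\dbar_E : W \to L$ is Fredholm. A functional annihilating its image is a holomorphic $E^*$-valued 1-form away from $z_0$, so it is zero if it vanishes on the interior of $R$. Thus the image has a finite-dimensional complement consisting of smooth forms supported in $R$. We obtain bounded linear operators $G : L \to W$ and $\Pi$, where $\Pi$ has finite rank and takes values in such forms, with
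\begin{equation} \label{eq:inverse}
\dbar_E G + \Pi = \id.
\end{equation}

These operators can be chosen continuously in $p$. Indeed, identify the bundles $E$ for nearby parameters by parallel transport. The sum of $\dbar_E$ and the inclusion of a fixed complement stays surjective for nearby $p$, so it has a right inverse continuous in $p$. Now patch by a partition of unity on $P$. In the real case we also average, so that $G$ and $\Pi$ commute with $\tau$.

Let $\mathbb{B}$ be the complex Banach space of pairs $(v,\eta)$ of class $C^{1/2}$, where $v$ is a section of $E$ (vanishing at $z_0$ in the based case) and $\eta$ is an $E$-valued $(0,1)$-form supported in $R$. Since $W^{1,8} \subseteq C^{3/4}$, the operator $(G,\Pi) : L \to \mathbb{B}$ is compact.

\smallskip
\emph{Step 2: the equation.} We look for the solution in the form
\begin{equation} \label{eq:ansatz}
\sigma = F_j(g, b_j, t_j) \ \text{ on } D_j, \qquad \sigma = g \ \text{ elsewhere},
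\end{equation}
with $g = \exp_s v$ and constant vectors $b_j$. Let
\[
\kappa_j = \theta \lambda h^2 \, z_j^{-1} \, \dbar\big( \chi(z_j/h) \big).
\]
This smooth form is supported in the annulus $h/2 \le |z_j| < h$ and equals $\dbar t_j$ away from $w_j$. By the Cauchy--Pompeiu formula,
\begin{equation} \label{eq:kappa}
|\kappa_j| \le C\theta\lambda, \qquad \int_{D_j} \kappa_j(\partial_{\bar{z}_j}) \, dA = -\pi\theta\lambda h^2,
\end{equation}
where $dA$ is Lebesgue measure in the coordinate $z_j$. We claim that $\sigma$ is holomorphic if $v \in W$ and
\begin{equation} \label{eq:main}
\dbar g + \sum_j Y_j(g,b_j,t_j)\, \kappa_j = 0.
\end{equation}
On the disc $|z_j| < h/2$, the equation says that $g$ is holomorphic. So is the map $t_j$ to $\CP^1$, and hence so is $\sigma$, including at $w_j$. On the part of $D_j$ where $|z_j| > h/4$ we have $|t_j| \le 4\lambda h < \delta$ for small $h$, and the chain rule gives $\dbar\sigma = \partial_x F_j \,(\dbar g + Y_j \kappa_j) = 0$. Outside the supports of the $t_j$ we have $\sigma = g$ and $\dbar g = 0$. The claim follows by Weyl's lemma.

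We now express the $b_j$ in terms of an unknown $(v,\eta) \in \mathbb{B}$ with $\|(v,\eta)\| < \theta\varepsilon$, where $\varepsilon \le 1$ is small. Partition $R$ into measurable cells, one for each point of the mesh and each within distance $Ah$ of its point. Do this symmetrically in the real case. Let $R_j$ be the cell of $w_j$, and let $|R_j| = O(h^2)$ be its area in the coordinate $z_j$. Define
\begin{equation} \label{eq:b}
c_j = \frac{|R_j|}{\pi\theta\lambda h^2} \, (\alpha + \eta)_{w_j}(\partial_{\bar{z}_j}) \in E_{w_j}, \qquad b_j = \Lambda_j(g(w_j))^{-1} \, e(v(w_j)) \, c_j.
\end{equation}
Then $|b_j| \le C/\lambda$ with $C$ independent of $\lambda$. Fix $\lambda$ so large that $|b_j| < \delta/2$. From here on constants may depend on $\lambda$. For small $\varepsilon$ and $h$, the values of $g$ on $D_j$ lie within $\delta/2$ of $s(w_j)$, so \eqref{eq:ansatz} is well defined. Put
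\[
\Xi(v,\eta) = \alpha + \eta + \sum_j e(v)^{-1} Y_j(g,b_j,t_j)\, \kappa_j, \qquad \Psi(v,\eta) = -r(v) - \Xi(v,\eta).
\]
By \eqref{eq:dbar}, equation \eqref{eq:main} reads $\dbar_E v = \Psi + \eta$. By \eqref{eq:inverse}, it holds at any fixed point of the map
\[
\mathcal{T}(v,\eta) = \big( G\Psi(v,\eta), \, -\Pi\Psi(v,\eta) \big).
\]

\smallskip
\emph{Step 3: the estimate.} The form $\Xi$ is not small, but it oscillates at scale $h$ with small mean. We will deduce that
\begin{equation} \label{eq:weak}
\| (G,\Pi)\, \Xi \|_{\mathbb{B}} \le \theta \, \gamma(h), \qquad \gamma(h) \to 0 \ \text{ as } h \to 0,
\end{equation}
uniformly in all the other variables.

Trivialize $E$ near $w_j$ by radial parallel transport. On the support of $\kappa_j$ we have $t_j = O(h)$, while $v$ and $g$ differ from their values at $w_j$ by $O(h^{1/2})$. So \eqref{eq:Y} and \eqref{eq:b} give $e(v)^{-1} Y_j = c_j + O(h^{1/2})$ there. The supports of the $\kappa_j$ are disjoint, and therefore
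\[
\Xi = \alpha + \eta + \sum_j c_j \kappa_j + O(\theta h^{1/2}), \qquad \|\Xi\|_{L^\infty} \le C\theta.
\]
Let $\psi$ be a smooth $E^*$-valued $(1,0)$-form. By \eqref{eq:kappa} and \eqref{eq:b}, the two integrals in
\[
\int_{R_j} \psi \wedge (\alpha + \eta) + \int_{D_j} \psi \wedge c_j \kappa_j
\]
cancel exactly if the coefficients of $\psi$ and of $\alpha + \eta$ are frozen at $w_j$. Since $\|\alpha + \eta\|_{C^{1/2}} \le C\theta$, their sum is $O(\theta h^{5/2} \|\psi\|_{C^1})$. There are $O(h^{-2})$ cells, and the cell of $z_0$, if present, has area $O(h^2)$. Hence
\[
\left| \int_B \psi \wedge \Xi \right| \le C \theta h^{1/2} \|\psi\|_{C^1}.
\]
Take any sequence of data with $h \to 0$, and pass to a subsequence along which $p$ converges. Then $\Xi/\theta$ tends to zero weakly in $L$, and the operators $(G,\Pi)$ converge in norm to a compact operator. Thus $(G,\Pi)\,\Xi/\theta \to 0$ in $\mathbb{B}$, which proves \eqref{eq:weak}.

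\smallskip
\emph{Step 4: the fixed point.} On the ball of radius $\theta\varepsilon$ we now have $\|\mathcal{T}\| \le C\theta^2\varepsilon^2 + \theta\gamma(h)$. Choose first $\varepsilon$ and then $h_0$ so that this is at most $\theta\varepsilon/8$. Every ingredient of $\Psi$ is holomorphic in $(v,\eta)$, so $\mathcal{T}$ is a holomorphic map. By Cauchy's estimate, its derivative has norm at most $1/4$ on the closed ball of radius $\theta\varepsilon/2$. Hence $\mathcal{T}$ is a contraction of this ball. Its unique fixed point depends continuously on $(p,\theta)$. In the real case $\mathcal{T}$ commutes with $\tau$, so the fixed point is invariant. In the based case $v(z_0) = 0$. Formula \eqref{eq:ansatz} thus defines holomorphic sections $\sigma^\theta_p$ of the required kind, and we put $\sigma_p = \sigma_p^1$.

Scaling $v$ and the $b_j$ linearly to zero gives the homotopy in (a). Where $|z_j| \ge h^{3/2}$ we have $|t_j| \le \lambda h^{1/2}$, so $\dist(\sigma,s) \le C(\varepsilon + h^{1/2})$. This gives (b) once $\varepsilon$ and $h_0$ are small.

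For (c), let $p \in Q$, so that $\alpha = 0$. At $(v,\eta) = 0$ we have $b_j = 0$, and \eqref{eq:Y} and \eqref{eq:kappa} give $\mathcal{T}(0) = O(\theta^2)$. The fixed point is therefore $O(\theta^2)$, and \eqref{eq:b} gives $b_j = O(\theta)$. As $\theta \to 0$, then, $g \to s$ uniformly and $b_j \to 0$. For each $c > 0$ the set where $|t_j| \ge c$ shrinks to $w_j$, and on it $\sigma^\theta$ approaches $f_j \circ t_j$. Outside these sets $\sigma^\theta$ is within $O(c)$ of $g$. This is the convergence claimed in (c).
\end{proof}

For a single section, teeth can always be chosen, and we obtain the following result.

\begin{theorem} \label{thm:sections}
Let $q : \cX \to B$ be a holomorphic submersion over a compact connected Riemann surface, and let $K \ne B$ be a compact subset, possibly empty. Let $s$ be a continuous section which is holomorphic near $K$ and takes good values outside $K$. Then there is a holomorphic section $\sigma$ which is arbitrarily close to $s$ on $K$, agrees with $s$ to any prescribed order at finitely many given points of $K$, and is homotopic to $s$ with finitely many very free curves attached. If $s$ and $K$ are invariant under a real structure whose fixed points in $B$ all lie in $K$, then $\sigma$ can be chosen invariant.
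\end{theorem}

\begin{proof}
We first ignore the interpolation. Choose a compact neighborhood $K' \ne B$ of $K$ near which $s$ is holomorphic, and let $R$ be the closure of $B \setminus K'$. Approximate $s$ by a smooth section without changing it near $K'$. Its values on $R$ remain good, by Lemma \ref{lem:jet}. In the real case these choices can be made invariant, since $\tau$ acts freely over $B \setminus K$.

If $f$ is a tooth at $x$, then $F_f(x',0,\cdot)$ is a tooth at every nearby point $x'$. Covering $s(R)$ by finitely many small compact neighborhoods, we obtain a compact set $\mathcal{C}$ containing a tooth at each point of $s(R)$. Apply Proposition \ref{prop:gluing} with $P$ a point. For small $h$ the discs $D_j$ miss $K$, so (a) and (b) give the claim.

Interpolation reduces to approximation by blowing up, as in \cite{hassett-tsch}. Let $z$ be a coordinate centered at one of the given points. Blow up $\cX$ at the value of the section over $z = 0$, lift the section, and repeat, $m$ times in all. Near $z = 0$ the lifted section lies in the chart $(z,y')$ defined by $y = s(z) + z^m y'$, where the projection is a submersion. A holomorphic section close to it at $z = 0$ also passes through this chart, so its image in $\cX$ agrees with $s$ modulo $z^m$. Nothing has changed over $B \setminus K$. It remains to apply the first part to the open subset of the blow-up on which the projection is a submersion. In the real case we blow up conjugate points simultaneously.
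\end{proof}

\section{Twistor spaces of hypercomplex and quaternionic manifolds}
Let $M$ be a connected \emph{hypercomplex} manifold, with complex structures $I$, $J$, $K$ satisfying the quaternionic relations. Its \emph{twistor space} is $Z = M \times \CP^1$, where $\CP^1$ is the sphere of unit imaginary quaternions. The complex structure at $(m,u)$ acts by $u$ on $T_mM$ and in the standard way on $T_u\CP^1$. More generally, a connected quaternionic manifold \cite{salamon} or self-dual 4-manifold \cite{ahs} has a twistor space, which is a complex manifold fibred smoothly over $M$ by round 2-spheres.

In every case these spheres, the \emph{twistor lines}, are holomorphic curves whose normal bundle is a sum of copies of $\mathcal{O}(1)$. They are therefore very free, and this is all that we will use. We write $\ell$ for their homology class.

By Theorem \ref{thm:balanced}, every twistor space is balanced. If $Z$ is compact, finitely many forms $\Phi_\mu$ with $\mu$ supported near twistor lines suffice. The balanced class is then Poincar\'e dual to a positive multiple of $\ell$, so the degree that enters the definition of stability is the degree on a twistor line.

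Let $\Sigma$ be a compact connected Riemann surface, and fix base points $z_0 \in \Sigma$ and $x_0 \in Z$. Let $\Hol(\Sigma,Z) \subseteq \Map(\Sigma,Z)$ be the spaces of based holomorphic and based continuous maps. Pinching a small circle through $z_0$ gives a map $\Sigma \to \Sigma \vee S^2$. Mapping the sphere to the twistor line through $x_0$ defines the \emph{stabilization}
\[
S : \Map(\Sigma,Z) \longrightarrow \Map(\Sigma,Z).
\]
It is a homotopy equivalence, whose inverse attaches the line with the opposite orientation. Any map from a compact metric space to $\Map(\Sigma,Z)$ is homotopic to a compact family of smooth maps, so nothing is lost by considering only these.

\begin{theorem} \label{thm:twistor}
Let $Z$ be a twistor space, and let $s_p : \Sigma \to Z$, $p \in P$, be a compact family of smooth based maps. Let $Q \subseteq P$ be a closed subset such that $s_p$ is holomorphic for $p \in Q$. Then for every sufficiently large $k$ there is a continuous map $\sigma : P \to \Hol(\Sigma,Z)$ with the following properties.
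\begin{enumerate}
\item[(i)] It is homotopic to $S^k \circ s$ in $\Map(\Sigma,Z)$.
\item[(ii)] Its restriction to $Q$ is obtained from $s$ by attaching twistor lines and smoothing. More precisely, it is the member $\theta = 1$ of a continuous family $\sigma^\theta : Q \to \Hol(\Sigma,Z)$, $0 < \theta \le 1$. As $\theta \to 0$, the graph of $\sigma_p^\theta$ converges to the graph of $s_p$ with branched covers of twistor lines, of total degree $k$, attached at fixed points of $\Sigma$.
\end{enumerate}
\end{theorem}

Part (i) is the surjective half of Segal's theorem in stable form. For the injective half, take $P = P_0 \times [0,1]$ and $Q = P_0 \times \{0,1\}$. The theorem then says that two holomorphic families which are homotopic through smooth maps become homotopic through holomorphic maps after attaching twistor lines and smoothing.

\begin{proof}
We apply Proposition \ref{prop:gluing} in the based case, with $\cX = \Sigma \times Z$ and $B = R = \Sigma$. The point is to choose the teeth continuously in $p$.

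An $h$-mesh of $\Sigma$ has $a_1 h^{-2} \le N \le a_2 h^{-2}$ for small $h$, with constants $a_1, a_2 > 0$. Fix an integer $m_0 \ge 2a_2/a_1$. Given a large $k$, put $h^2 = 2a_2/k$. Then $2N \le k \le m_0 N$, so we can write $k = m_1 + \cdots + m_N$ with $2 \le m_j \le m_0$.

Let $\widetilde{Z}$ be the space of holomorphic isometries from $\CP^1$ onto twistor lines. Evaluation at $0$ makes it a circle bundle over $Z$. Let $\mathcal{C}$ consist of the maps $t \mapsto (w, l(t^m))$, where $w \in \Sigma$, $2 \le m \le m_0$, and $l \in \widetilde{Z}$ lies over the compact set $\bigcup_p s_p(\Sigma)$. This is a compact set of teeth, independent of $k$.

Fix $l_0 \in \widetilde{Z}$ over $x_0$. Join $z_0$ to the points $w_j$ by embedded arcs $\gamma_j$ which meet only at $z_0$. The homotopy $(p,u) \mapsto s_p(\gamma_j(u))$ starts at the constant map $x_0$. It therefore lifts to a homotopy in $\widetilde{Z}$ starting at $l_0$. Let $l_{j,p}$ be its endpoint, and put $f_{j,p}(t) = (w_j, l_{j,p}(t^{m_j}))$.

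For large $k$, Proposition \ref{prop:gluing} now gives a holomorphic family $\sigma$ which satisfies (ii) and is homotopic to $s^\sharp$. Slide each attached sphere back along its arc $\gamma_j$, using the lifted homotopy. This deforms $s^\sharp$ to the family $s$ with the fixed spheres $l_0(t^{m_j})$ attached at the base point. Since $\sum m_j = k$, that family is homotopic to $S^k \circ s$.
\end{proof}

\begin{corollary}
For every twistor space $Z$, the group $H_2(Z,\mathbb{Z})$ is generated by compact holomorphic curves. If $M$ is hypercomplex and $u : \Sigma \to M$ is continuous, then for all large $k$ there is a holomorphic map $\Sigma \to Z = M \times \CP^1$ whose first component is homotopic to $u$ and whose second component has degree $k$.
\end{corollary}

\begin{proof}
Every class $\beta \in H_2(Z,\mathbb{Z})$ is represented by a map from a compact connected Riemann surface. By Theorem \ref{thm:twistor} with $P$ a point, $\beta + k\ell$ is represented by a holomorphic curve for large $k$, and so is $\ell$. For the second claim, start from the map $(u,\mathrm{const})$. Attaching a twistor line does not change the homotopy class of the first component, and it adds one to the degree of the second.
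\end{proof}

\begin{corollary}
Let $Z$ be a compact simply connected twistor space, such as that of a K3 surface, and let $\beta \in H_2(Z,\mathbb{Z})$ and $i \ge 1$. For all large $k$, the inclusion
\[
\Hol_{\beta + k\ell}(\CP^1,Z) \longrightarrow \Omega^2_{\beta + k\ell} Z
\]
of the based maps of class $\beta + k\ell$ is surjective on $H_j$ and, for a suitable base point, on $\pi_j$ for all $j \le i$.
\end{corollary}

\begin{proof}
The homotopy and homology groups of $\Omega^2_\beta Z$ are finitely generated, by Serre's finiteness theorems. So some map from a connected finite complex $P$ to $\Omega^2_\beta Z$ is surjective on them in degrees at most $i$. Apply Theorem \ref{thm:twistor}, and recall that $S^k$ is a homotopy equivalence.
\end{proof}

\section{Rationally connected varieties}
A smooth projective variety is \emph{rationally connected} if, over an uncountable algebraically closed extension of its field of definition, it is irreducible and two general points lie on a rational curve. We use the following known facts, all in characteristic zero.
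\begin{enumerate}
\item[1.] A rationally connected complex variety is simply connected, and if it has positive dimension, each of its points lies on a very free curve. Rational connectedness is preserved in smooth projective families, and smooth hypersurfaces of degree $d \le n$ in $\mathbb{P}^n$ are rationally connected (\cite{campana,kmm}; \cite{kollar}, IV.3 and V.2).
\item[2.] A rationally connected variety over the function field of a complex curve has a rational point \cite{ghs}.
\item[3.] Consider a proper dominant morphism from a variety to a smooth curve over a field $k$, with rationally connected generic fibre. Its fibre over any $k$-point contains a $k$-subvariety whose smooth projective models are rationally connected \cite{hogadi-xu}.
\end{enumerate}
A variety over the function field of a curve satisfies \emph{weak approximation} if its rational points are dense in the product of its points over any finite set of completions. We end with the consequences of Theorem \ref{thm:sections} in this setting.

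\begin{corollary} \label{cor:algebraic}
Let $X$ be a smooth projective rationally connected variety over a field $k$.
\begin{enumerate}
\item[(a)] If $k = \mathbb{C}$, then $H_2(X,\mathbb{Z})$ is generated by rational curves. In particular, $X$ satisfies the integral Hodge conjecture for 1-cycles.
\item[(b)] If $k$ is the function field of a complex curve, then $X$ satisfies weak approximation.
\item[(c)] If $k$ is the function field of a smooth projective geometrically connected real curve without real points, then $X$ has a $k$-point and satisfies weak approximation. Consequently such a field is $C_1$: every hypersurface of degree $d \le n$ in $\mathbb{P}^n_k$ has a $k$-point.
\end{enumerate}
\end{corollary}

\begin{proof}
We may assume $\dim X > 0$.

(a) Since $X$ is simply connected, every $\beta \in H_2(X,\mathbb{Z})$ is represented by a continuous map $\CP^1 \to X$. Apply Theorem \ref{thm:sections} to its graph, with $K$ empty. We get a rational curve of class $\beta + \sum_j [f_j]$, where the $f_j$ are also rational curves.

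(b) Let $B$ be the smooth projective curve with function field $k$, and let $\bar{\cX} \to B$ be a projective model of $X$ with smooth total space. Let $\cX$ be the open subset on which the projection is a submersion. Every section, formal or holomorphic, lies in $\cX$. Given formal sections at the points of a finite set $T \subseteq B$, we must find a global section agreeing with them to a prescribed order $m$. Using fact 2 to supply further formal sections, we may assume that $T$ is nonempty and contains all points with singular fibre.

Truncating Taylor series in a chart of $\cX$ gives holomorphic sections with the required $m$-jets near disjoint closed discs around the points of $T$. Over the complement of the open discs, $\bar{\cX}$ is a smooth fibre bundle whose fibres are rationally connected, hence connected and simply connected. The base has real dimension two, so there is no obstruction to extending a section from its boundary. We obtain a continuous section $s$ over $B$ which is holomorphic near $T$. Its values outside $T$ are good by fact 1. Theorem \ref{thm:sections} with $K = T$ gives a holomorphic section with the same $m$-jets, and this section is algebraic by Chow's theorem.

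(c) Take the curve and the model over $\mathbb{R}$. Their complex points then carry a real structure $\tau$ which acts freely on $B$. The places of $k$ correspond to pairs of conjugate points, and their completions are isomorphic to $\mathbb{C}((z))$. Formal sections exist at every place, by fact 2 applied after extending scalars to $\mathbb{C}$. Choose $T$, the discs and the local sections as in (b), in conjugate pairs. Outside the discs, $\bar{\cX}/\tau \to B/\tau$ is again a fibre bundle over a surface with connected and simply connected fibres. So the local sections extend to a $\tau$-invariant continuous section. Theorem \ref{thm:sections} gives an invariant holomorphic section with the prescribed jets. It is algebraic and defined over $\mathbb{R}$, so it is a $k$-point of $X$.

Finally, any hypersurface of degree $d \le n$ in $\mathbb{P}^n_k$ is a member of a pencil whose generic member is smooth, hence rationally connected. By fact 3 it receives a morphism from a smooth projective rationally connected $k$-variety, and we have just seen that such a variety has a $k$-point.
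\end{proof}

\end{document}
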